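\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathcal X}
\newcommand{\wt}{\mathrm{wt}}

\begin{document}
\title{Cluster complexes of higher Teichm\"uller spaces\\ are homotopy spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction, definitions and first examples}

The combinatorial approach to Teichm\"uller theory rests on Harer's theorem that
the arc complex of a punctured surface is contractible \cite{H}. It implies, for
instance, that all relations between flips follow from squares and pentagons.

Fock and Goncharov \cite{FG} carried this picture over to cluster ensembles. The
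arc complex becomes the cluster complex. Their quantum space and their motivic
dilogarithm class are constructed for the groupoid in which only the rank two
relations between mutations are imposed. They formulated the hypothesis that
there are no other relations, and expected it to hold in many cases.

We determine the homotopy type of the cluster complex in their main example, the
space $\X_{PGL_m,S}$ of framed local systems on a closed surface with $s$
punctures. It is a sphere of dimension $(m-1)s-1$. The part of it of dominant
weight is contractible, and this is Harer's theorem for all $m$. As a consequence,
the hypothesis is false for $PGL_3$ on a once-punctured surface.

For $m>2$ the quivers in question are almost always of infinite mutation type.
Our proof needs no description of their seeds. It replaces surgery of arcs by
linear programming on the tropical $\X$-space.

\subsection{The cluster complex and the weight map}

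Let $Q$ be a quiver without loops, $2$-cycles or frozen vertices. Denote by $I$
its set of vertices, $n=|I|$, and by $B=(b_{ij})$ its skew-symmetric exchange
matrix. In the notation of \cite{FG}, $b_{ij}=\varepsilon_{ji}$. The {\it cluster
complex} $C$ has the cluster variables as vertices and the clusters as maximal
simplices. It has dimension $n-1$, and the cluster modular group $\Gamma$ acts on it.

Put
$$
V:=\R^I/{\rm Im}\,B,\qquad f:=\dim V .
$$
Give the $i$-th initial variable the class of the basis vector $e_i$ as its degree.
Then every cluster variable $x$ is homogeneous. Its degree $\wt(x)\in V$ is its
{\it weight}.

Let $\Omega$ be the cone over $C$, with the weak topology. Its points are the
cluster monomials with non-negative real exponents. The weights extend to a map
$\wt:\Omega\to V$, linear on each cone. Let $C_0\subset C$ be the set of rays of
weight zero, and $\mathbb S(V)$ the sphere of rays in $V$. We get a
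$\Gamma$-equivariant map
\begin{equation}\label{wt}
\wt:\ C-C_0\longrightarrow \mathbb S(V)\cong S^{f-1}.
\end{equation}

We call $Q$ {\it reddening} if it has a reddening sequence of mutations. In this
case its Donaldson--Thomas transformation is an element $\sigma\in\Gamma$, see
Section \ref{back}.

\begin{theorem}\label{A}
Let $Q$ be reddening. For every non-empty convex polytope $P\subset V-\{0\}$ the
space $\Omega_P:=\{z\in\Omega\mid \wt(z)\in P\}$ is contractible. The map
(\ref{wt}) is a homotopy equivalence.
\end{theorem}

\begin{theorem}\label{B}
Let $Q$ be reddening and $\sigma^2=1$. Then $C_0$ is empty. Hence $C$ is homotopy
equivalent to $S^{f-1}$.
\end{theorem}

{\bf Examples}. 1. If $Q$ has no arrows, then $\sigma^2=1$ and $f=n$. The complex
$C$ is the boundary of a cross-polytope.

2. In type $A_2$ the complex $C$ is a pentagon and $f=0$. So the condition
$\sigma^2=1$ cannot be dropped.

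3. The Markov quiver is not reddening. It has $f=1$, and all its cluster variables
have the same weight. So (\ref{wt}) is not even surjective.

\subsection{The main example: higher Teichm\"uller spaces}

Let $S$ be a closed oriented surface of genus $g$ with $s\ge1$ punctures, and let
$m\ge2$. We assume that
\begin{equation}\label{adm}
g+s\ge3,\qquad (m,s)\ne(2,1).
\end{equation}
The space $\X_{PGL_m,S}$ has a cluster structure with $n=(m^2-1)(2g-2+s)$
\cite{FG1}. Let $C_{m,S}$ be its cluster complex.

The symplectic leaves of $\X_{PGL_m,S}$ are cut out by the eigenvalues of the
monodromies around the punctures, see \cite[Sections 1.4 and 1.5]{FG}. So $V$ is
the sum of $s$ copies of the real weight space of $SL_m$, and $f=(m-1)s$. Let
$V^+\subset V$ be the product of the closed dominant Weyl chambers. Denote by
$C^+_{m,S}\subset C_{m,S}$ the set of rays with weight in $V^+$.

\begin{theorem}\label{C}
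Assume (\ref{adm}).

a) The weight map $C_{m,S}\to S^{(m-1)s-1}$ is defined everywhere and is a homotopy
equivalence.

b) The dominant part $C^+_{m,S}$ is contractible.
\end{theorem}

For $m=2$ the complex $C_{2,S}$ is the tagged arc complex, and $C^+_{2,S}$ is the
ordinary arc complex. Here a loop around a puncture is the midpoint of the edge
joining the two taggings of the arc inside it.

\subsection{Relations between mutations}

A {\it relation} is a closed path in the exchange graph $E$. Call it {\it local} if
all its clusters share a cluster variable, so that it comes from a proper full
subquiver of some seed. Let $N\subset\pi_1(E)$ be the normal subgroup generated by
the local relations. For $n\ge3$ it contains the squares and the pentagons.

\begin{theorem}\label{D}
Let $Q$ be reddening.

a) If $f\ge3$, then $N=\pi_1(E)$: every relation follows from local ones.

b) If $f=2$ and $\sigma^2=1$, then $\pi_1(E)/N\cong\Z$. However $\sigma$ is written
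as a sequence of mutations, the relation $\sigma^2=1$ represents an odd integer.
\end{theorem}

Recall the special modular group $\widehat\Gamma$ of \cite{FG}, in which only the
rank two relations are imposed. The hypothesis of \cite[Section 2.6]{FG} says that
$\widehat\Gamma\to\Gamma$ is an isomorphism.

\begin{corollary}\label{E}
For $\X_{PGL_3,S}$, where $S$ has genus $g\ge2$ and one puncture, the kernel of
$\widehat\Gamma\to\Gamma$ surjects onto $\Z$. The involution $\sigma$ has no lift
of finite order to $\widehat\Gamma$.
\end{corollary}

Two questions remain open. For $(m-1)s\ge3$, Theorem \ref{D} reduces the hypothesis
to proper subquivers but does not decide it. For surfaces with marked points on the
boundary, Theorems \ref{A} and \ref{D}a) apply whenever the quiver is reddening,
but we do not determine $C_0$.

\vskip2mm
In finite type the cluster complex is the boundary of a polytope \cite{CFZ}. For
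$m=2$, Theorem \ref{C}b) is due to Harer \cite{H}, with a proof by surgery in
\cite{Ha}. Theorem \ref{C}a) for $m=2$ is due to Fomin, Shapiro and Thurston
\cite{FST}, who also found the extra relation on twice-punctured surfaces. Further
relations which do not follow from squares and pentagons were studied by Kim and
Yamazaki \cite{KY}. Fraser and Pylyavskyy \cite{FP} investigated the weights of
cluster variables at punctures for general $m$.

The convex functions used below are built from tropical $F$-polynomials. They are
close to the pairings of Fei \cite{Fei} and Cao \cite{Cao}. The convexity of
tropicalized regular functions goes back to \cite[Section 4]{FG} and \cite{GHKK}.
The essential geometric input is the calculation of $\sigma$ by Goncharov and Shen
\cite{GS}.

\subsection{Plan of the paper}

Section \ref{back} lists the known results we use. Section \ref{tests} introduces
test functions and proves the key Proposition \ref{key} on their zeros. We deduce
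Theorem \ref{A} in Section \ref{fib}, Theorems \ref{B} and \ref{C} in Section
\ref{inv}, and Theorem \ref{D} in Section \ref{rel}.

\section{Tropical points and $F$-polynomials}\label{back}

Set $[a]_+=\max(a,0)$. A seed $t$ provides coordinates $A_i$ and $X_i$, with
$p^*X_j=\prod_iA_i^{b_{ij}}$. The mutation at $k$ acts by
\begin{equation}\label{Xmut}
X_k'=X_k^{-1},\qquad X_j'=X_jX_k^{[b_{kj}]_+}(1+X_k)^{-b_{kj}}\quad(j\ne k).
\end{equation}
Each seed identifies the set $\mathcal T$ of real tropical points of $\X$ with
$\R^I$. We call this identification the {\it chart} $t$. The charts are related by
\begin{equation}\label{tmut}
z_k'=-z_k,\qquad z_j'=z_j+[b_{kj}]_+z_k-b_{kj}[z_k]_+\quad(j\ne k).
\end{equation}

We use four known facts.

\vskip2mm
{\bf (F1)} \cite{FZ,DWZ,GHKK}. In any seed, a cluster variable can be written as
$x=A^{g_x}F_x(p^*X)$, where $g_x$ is its $g$-vector. Its $F$-polynomial $F_x$ has
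non-negative coefficients and constant term $1$. Under a mutation of the seed at
$k$, the vector $g_x$ changes by (\ref{tmut}), and
\begin{equation}\label{Fmut}
F_x(X)=X_k^{[\gamma]_+}(1+X_k)^{-\gamma}F'_x(X'),\qquad \gamma:=(g_x)_k .
\end{equation}
For a cluster monomial one adds the $g$-vectors and multiplies the $F$-polynomials.

\vskip2mm
{\bf (F2)} \cite{GHKK,CL}. In every chart, the cones spanned by the $g$-vectors of
the clusters form, with their faces, a simplicial fan realizing $C$. So we regard
$\Omega$ as a subset of $\mathcal T$, and call these cones and their faces {\it
cluster cones}. The clusters containing a given simplex of $C$ span a connected
subgraph of $E$.

\vskip2mm
{\bf (F3)} \cite{Mu,GS}. A quiver is reddening exactly when some cluster has the
$g$-vectors $-e_i$, $i\in I$. This property is preserved by mutations and by passing
to full subquivers. Suppose that it holds. Then $\sigma\in\Gamma$ carries the
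cluster of any seed $t$ to the cluster with $g$-vectors $-e_i$ in the chart $t$.
Let $F_i$ be the $F$-polynomial, in the seed $t$, of the variable with $g$-vector
$-e_i$. By the separation formula of \cite{FZ},
\begin{equation}\label{DT}
\sigma^*X_j=X_j^{-1}\prod_iF_i(X)^{b_{ij}} .
\end{equation}
Since $\sigma$ permutes the clusters, the maximal cluster cones are precisely the sets
$$
D_t:=\{z\in\mathcal T\mid z_i\le0 \mbox{ for all } i\in I, \mbox{ in the chart } t\}.
$$

\vskip2mm
{\bf (F4)} \cite{CL,Mu,GHKK}. Fix a seed and a subset $J\subset I$. Let $Q_J$ be the
full subquiver on $J$, and $\pi:\R^I\to\R^J$ the projection. For a polynomial $F$
let $F|_J$ be obtained by setting $X_i=0$ for $i\notin J$. For every cluster $c$ of
$Q$ there is a cluster $c'$ of $Q_J$ with the following property. For each $x\in c$,
the pair $(\pi g_x,F_x|_J)$ consists of the $g$-vector and the $F$-polynomial of a
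monomial in $c'$.

\vskip2mm
In (F4), the assertion on $g$-vectors is the enough $g$-pairs property of \cite{CL}.
The assertion on $F$-polynomials follows from it. Indeed, cluster monomials are theta
functions \cite{GHKK}, and setting $X_i=0$ for $i\notin J$ turns the scattering
diagram of $Q$ into the pull back of that of $Q_J$ \cite{Mu}.

Taking $J=\{i\}$ in (F4) gives $F_i|_J=1+X_i$. Therefore
\begin{equation}\label{mon}
F_i \mbox{ contains the monomial } X_i .
\end{equation}

\section{Test functions and their zeros}\label{tests}

From now on $Q$ is reddening.

\subsection{Test functions}

For a polynomial $F$ and $z\in\R^I$ let $F[z]$ be the maximum of $d\cdot z$ over the
monomials $X^d$ of $F$.

\begin{definition}
A {\em test} is a function on $\mathcal T$ given in some chart by
\begin{equation}\label{test}
\varphi(z)=\nu\cdot z+\sum_xa_xF_x[z],\qquad\mbox{where}\qquad B\nu=\sum_xa_xg_x .
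\end{equation}
Here $\nu\in\R^I$, the sums are over finitely many cluster variables, and $a_x\ge0$.
The test is {\em full} if $a_x>0$ for all the variables of some cluster.
\end{definition}

We regard the numbers $a_x$ as a part of the data of a test. Tests form a convex cone.

\begin{lemma}\label{chart}
A test has the form (\ref{test}) in every chart, with the same $a_x$. In particular,
it is convex in every chart and linear on every cluster cone.
\end{lemma}

{\bf Proof}. The function $\varphi$ is the tropicalization of the function
$\Phi=X^\nu\prod F_x(X)^{a_x}$ on $\X(\R_{>0})$. The condition on $\nu$ says that
$p^*\Phi=\prod x^{a_x}$. Rewrite $\Phi$ using (\ref{Xmut}) and (\ref{Fmut}). The
factor $1+X_k$ appears with the exponent $(B\nu)_k-\sum a_x(g_x)_k=0$. Thus
$\Phi=(X')^{\nu'}\prod F'_x(X')^{a_x}$ for some $\nu'$. The equality
$p^*\Phi=\prod x^{a_x}$ gives the required condition on $\nu'$.

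Convexity is now clear. In the chart $t$ all the functions $F_x[z]$ vanish on $D_t$,
which gives linearity. The lemma is proved.

\vskip2mm
We need three kinds of tests.

i) {\it Casimirs}. If all $a_x$ vanish, then $\nu\in{\rm Ker}\,B=V^*$, and the test is
linear in every chart. These tests define a map $\wt:\mathcal T\to V$, linear and
surjective in every chart. On $\Omega$ it is the weight map of Section 1.1.

ii) {\it The test of a seed}. In the chart $t$, put $a_x=1$ for the $2n$ variables
with $g$-vectors $\pm e_i$, and $\nu=0$. We get a full test
$\psi_t(z)=\sum_iF_i[z]$. By (\ref{mon}) we have $F_i[z]\ge[z_i]_+$. Therefore
\begin{equation}\label{psi}
\psi_t\ge0,\qquad \psi_t^{-1}(0)=D_t .
\end{equation}

iii) {\it A positive test}. By (F3), the positive orthant of the chart $t$ is $D_{t'}$
for some seed $t'$. So $\psi_+:=\psi_t+\psi_{t'}$ is a full test, strictly positive
outside the origin. We fix one such test.

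\subsection{The zero set of a non-negative test}

\begin{proposition}\label{key}
Let $\chi$ be a full test with $\chi\ge0$ on $\mathcal T$. Then its zero set $Z(\chi)$
is a cluster cone.
\end{proposition}

{\bf Proof}. We use induction on $n$, the case $n=0$ being trivial. The set
$Z=Z(\chi)$ is a convex polyhedral cone in every chart. We may assume that $Z\ne\{0\}$.

\vskip2mm
{\it Step 1. If $Z$ contains a non-zero point of $\Omega$, then $Z$ is a cluster cone.}

The function $\chi$ is linear and non-negative on each $D_t$, so $Z\cap D_t$ is a face
of $D_t$. Hence $Z$ contains a ray $R$ of the cluster fan. Choose a chart $t$ in which
$R$ is spanned by $-e_k$, and write $\chi$ there as in (\ref{test}). Since
$\chi(-e_k)=0$, we have $\nu_k=0$.

Put $J=I-\{k\}$. Near $-e_k$, a monomial divisible by $X_k$ gives a negative value of
$d\cdot z$. It does not affect $F_x[z]$, as $F_x$ has constant term $1$. So near $-e_k$
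we have $\chi(z)=\chi_R(\pi z)$, where
$$
\chi_R(h):=\pi\nu\cdot h+\sum_xa_x\,F_x|_J[h],\qquad h\in\R^J .
$$
As $\nu_k=0$, the exchange matrix of $Q_J$ sends $\pi\nu$ to $\sum a_x\pi g_x$. By (F4),
$\chi_R$ is a test for $Q_J$. It is non-negative. It is also full. Indeed, if $c$ and
$c'$ are as in (F4), the vectors $\pi g_x$, $x\in c$, span $\R^J$. So each variable of
$c'$ occurs in one of the corresponding monomials.

The quiver $Q_J$ is reddening. By induction, $Z(\chi_R)$ is one of its cluster cones.
Mutations at the vertices of $J$ commute with $\pi$ and do not change the coordinates
of $-e_k$. After such mutations of $t$, we may assume that $Z(\chi_R)$ is a face of the
negative orthant of $\R^J$. Then $Z$ coincides near $-e_k$ with a face $G$ of $D_t$
containing $R$. Linearity of $\chi$ on $G$ and convexity of $Z$ give
\begin{equation}\label{loc}
G\subset Z\subset G+\R e_k .
\end{equation}
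In particular, $\dim Z=\dim G$.

Suppose that $\dim G\ge2$. Let $-e_l$ span another ray of $G$. By the same argument,
$Z$ coincides near $-e_l$ with a cluster cone $G'$ of dimension $\dim Z$. Near $-e_l$
we have $G\subset G'$. As the cluster cones form a fan, $G'=G$. Convexity in the chart
$t$ now gives $Z\subset G+\R e_l$. Together with (\ref{loc}), this yields $Z=G$.

Suppose that $G=R$. We have to exclude the case $Z=\R e_k$. In that case, after the
mutation at $k$ the set $Z$ is the union of the rays spanned by
$$
-e_k+\sum_j[b_{jk}]_+e_j\qquad\mbox{and}\qquad e_k-\sum_j[-b_{jk}]_+e_j .
$$
It is still convex, so these vectors are opposite. Thus $b_{jk}=0$ for all $j$, and $k$
is an isolated vertex. Exactly two cluster variables then have $(g_x)_k\ne0$. Their
$g$-vectors are $\pm e_k$, and every cluster contains one of them. Since $(B\nu)_k=0$,
they have the same coefficient $a$ in $\chi$, and $a>0$ because $\chi$ is full. One of
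them has the $F$-polynomial $1+X_k$. Hence $\chi(e_k)+\chi(-e_k)\ge a>0$, a contradiction.

\vskip2mm
{\it Step 2. A continuity principle.}

Call a test {\it critical} if it is full, non-negative, and vanishes at some non-zero
point. Call it {\it good} if moreover it vanishes at a non-zero point of $\Omega$. By
Step 1, the entire zero set of a good test lies in $\Omega$.

Let $\chi_u$, $u\in[0,1]$, be a continuous path of critical tests which involves
finitely many cluster variables. We claim that if one $\chi_u$ is good, then all are.

Fix a chart. Choose a finite complete fan $\Sigma$ of pointed cones on each of which
all the functions $F_x[z]$ involved are linear. Then $Z(\chi_u)$ is the convex hull of
the rays of $\Sigma$ on which $\chi_u$ vanishes. So for $u$ close to $u_0$ we have
$$
\{0\}\ne Z(\chi_u)\subset Z(\chi_{u_0}).
$$
If $\chi_u$ is good, then clearly $\chi_{u_0}$ is good. If $\chi_{u_0}$ is good, then
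$Z(\chi_{u_0})\subset\Omega$, so $\chi_u$ is good. Being good is therefore a locally
constant property, and the claim follows.

\vskip2mm
{\it Step 3. Every critical test $\chi$ is good.}

Pick $z\ne0$ with $\chi(z)=0$. There is a test $\ell$ with $\ell(z)\le0$ which is a
non-zero linear function in some chart. If $B$ is degenerate, take a non-zero Casimir
with a suitable sign. If $B$ is invertible, each cluster variable $x$ gives a test
$\varphi_x$, with $a_x=1$ and $\nu=B^{-1}g_x$. It is linear and non-zero in the chart
of any seed containing $x$. Since $\chi=\sum a_x\varphi_x$, one of the $\varphi_x$ is
non-positive at $z$, and we take it for $\ell$.

Let $\varphi$ be a test which is non-positive at some non-zero point, and $\psi$ a full
test which is positive outside the origin. Put
$$
\langle\varphi,\psi\rangle:=\varphi+\lambda\psi,\qquad
\lambda:=\max_{w\ne0}\frac{-\varphi(w)}{\psi(w)}\ \ge0 .
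$$
This test is non-negative and vanishes where the maximum is attained. It is critical if
$\varphi$ is full or takes a negative value. In a family involving finitely many cluster
variables, the maximum can be taken over the rays of a fan $\Sigma$ as in Step 2. So it
depends continuously on $\varphi$ and $\psi$.

The tests $\langle(1-u)\chi+u\ell,\psi_+\rangle$ form a path of critical tests from
$\chi$ to $\langle\ell,\psi_+\rangle$.

In the chart where $\ell$ is linear, it is negative at one of the points $\pm e_i$.
These points lie in $\Omega$. So $\ell$ takes a negative value on some $D_t$. Moving the
second argument along a segment, we continue the path to
$\langle\ell,\psi_t+\epsilon\psi_+\rangle$, for any $\epsilon>0$.

Take a fan $\Sigma$ on whose cones $\ell$, $\psi_t$ and $\psi_+$ are linear. By
(\ref{psi}), the cone $D_t$ is a union of cones of $\Sigma$, so $\ell<0$ on some ray of
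$\Sigma$ in $D_t$. As $\epsilon\to0$, the ratio $-\ell/(\psi_t+\epsilon\psi_+)$ tends to
$+\infty$ on this ray. It stays bounded on the rays of $\Sigma$ outside $D_t$. Hence for
small $\epsilon$ its maximum is attained in $D_t\subset\Omega$, and the end of the path
is good. By Step 2, $\chi$ is good.

Steps 1 and 3 together prove the proposition.

\section{Fibers of the weight map}\label{fib}

Fix a chart, so that $\mathcal T=\R^I$. Let $P\subset V-\{0\}$ be a non-empty convex
polytope, and
$$
L:=\{z\in\mathcal T\mid\wt(z)\in P\}.
$$
This is a non-empty convex polyhedron, and $\Omega_P=L\cap\Omega$. A non-negative test
$\psi$ is piecewise linear and convex. So it attains its minimum on $L$, along a convex
set $M(\psi)$.

\subsection{Minima are cluster monomials}

\begin{lemma}\label{min}
If $\psi$ is a non-negative full test, then $M(\psi)$ lies in a single cluster cone.
\end{lemma}

{\bf Proof}. For $v\in V$ let $\mu(v)$ be the minimum of $\psi$ on the fiber of
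$\wt:\mathcal T\to V$ over $v$. The function $\mu$ is finite, convex and positively
homogeneous. It is constant on the convex set $P':=\wt(M(\psi))$.

Take $v_0$ in the relative interior of $P'$, and a linear function $\delta$ on $V$ with
$\delta\le\mu$ and $\delta(v_0)=\mu(v_0)$. The restriction of $\delta$ to $P'$ is maximal
at $v_0$, and hence constant. So $\delta=\mu$ on $P'$. The function $-\delta\circ\wt$ is
a Casimir. Thus $\psi-\delta\circ\wt$ is a non-negative full test which vanishes on
$M(\psi)$. It remains to apply Proposition \ref{key}. The lemma is proved.

\vskip2mm
In particular, $\Omega_P$ is not empty.

\subsection{Proof of Theorem \ref{A}}

The space $\Omega_P$ is a polyhedral complex, so it suffices to show that each of its
compact subsets contracts in it. Such a subset lies in
$$
K=K_1\cup\ldots\cup K_r,\qquad K_i:=D_{t_i}\cap L\ne\emptyset,
$$
for some seeds $t_1,\ldots,t_r$. Let $\Delta$ be the simplex with vertices $1,\ldots,r$,
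and $\mathcal N\subset\Delta$ the nerve of the covering of $K$ by the convex sets $K_i$.
We will construct a map $h:\Delta\to\Omega_P$ which restricts to a homotopy equivalence
$\mathcal N\to K$. Since $\Delta$ is contractible, it will follow that the inclusion of
$K$ into $\Omega_P$ is null-homotopic.

For a point $\rho=(\rho_1,\ldots,\rho_r)$ of $\Delta$ consider the non-negative full test
$\psi_\rho:=\sum\rho_i\psi_{t_i}$. Subdivide $L$ into a finite complex of polyhedra,
containing no lines, on each of which all the $\psi_{t_i}$ are linear. The minimum of
$\psi_\rho$ is attained at a vertex of this complex, and $M(\psi_\rho)$ is a union of its
cells. The set of $\rho$ for which a given cell lies in $M(\psi_\rho)$ is defined by
finitely many non-strict linear inequalities.

Triangulate $\Delta$ so that all these sets, and all faces of $\Delta$, are subcomplexes.
Then $M(\psi_\rho)$ depends only on the open simplex $\tau$ containing $\rho$. Denote it
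by $M_\tau$. If $\tau'$ is a face of $\tau$, then $M_\tau\subset M_{\tau'}$.

Send the barycenter of each $\tau$ to a point of $M_\tau$. Extend affinely over the
barycentric subdivision, and call the resulting map $h$. The simplex of a flag
$\tau_0<\ldots<\tau_j$ is mapped into the convex set $M_{\tau_0}$. By Lemma \ref{min},
this set lies in $L$ and in a single cluster cone. So $h$ is a continuous map to $\Omega_P$.

Suppose that the support $\alpha$ of $\rho$ is a face of $\mathcal N$. By (\ref{psi}),
the minimum of $\psi_\rho$ on $L$ is zero, and $M(\psi_\rho)=\bigcap_{i\in\alpha}K_i$.
Therefore $h$ maps each closed face $\alpha$ of $\mathcal N$ into
$\bigcup_{i\in\alpha}K_i$. This union is star-shaped, and hence contractible. The
homotopy equivalence $\mathcal N\to K$ of the nerve theorem has the same property. By the
carrier lemma, the two maps are homotopic. This proves that $\Omega_P$ is contractible.

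Now let $O$ be a non-empty open convex subset of $V-\{0\}$. Every compact subset of $O$
lies in a polytope $P\subset O$. So the preimage of $O$ in $\Omega$ is weakly
contractible. The sets $O$ form a basis of the topology. By McCord's theorem \cite{Mc}, a
map which is a weak equivalence over each member of a basis is a weak equivalence. Hence
$$
\wt:\ \Omega-\wt^{-1}(0)\longrightarrow V-\{0\}
$$
is a weak equivalence. Passing to rays, we see that so is (\ref{wt}). Its source is an
open subset of a simplicial complex, so it is a homotopy equivalence. The theorem is proved.

\section{Involutive Donaldson--Thomas transformations}\label{inv}

\subsection{Proof of Theorem \ref{B}}

Let $z\in\Omega$ have weight zero. Choose a seed in whose chart all $z_i\ge0$. Then
$z=B\nu$ for some $\nu\in\R^I$. By (\ref{DT}), on $\X(\R_{>0})$ we have
$$
\sigma^*X^\nu=X^{-\nu}F,\qquad F:=\prod_iF_i(X)^{z_i}.
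$$
Applying $\sigma^*$ once more and using $\sigma^2=1$, we get $\sigma^*F=F$.

Let all the coordinates $X_j$ tend to zero. Then all $F_i$ tend to $1$, and so does $F$.
By (\ref{DT}), all $\sigma^*X_j$ tend to $+\infty$. But by (\ref{mon}),
$$
\sigma^*F\ \ge\ \prod_i(1+\sigma^*X_i)^{z_i}.
$$
This stays bounded only if $z=0$. So $C_0$ is empty, and the second claim follows from
Theorem \ref{A}. The theorem is proved.

\subsection{Proof of Theorem \ref{C}}

Goncharov and Shen \cite{GS} proved that, under (\ref{adm}), the Donaldson--Thomas
transformation of $\X_{PGL_m,S}$ is a cluster transformation. They showed that it is the
product of two commuting involutions. One is the duality of local systems. The other is
the action of the longest element of the Weyl group at all the punctures.

So the quiver is reddening and $\sigma^2=1$. Since $f=(m-1)s$, Theorem \ref{B} gives a).

The cone $V^+$ is polyhedral and contains no line. So there is a polytope
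$P\subset V-\{0\}$ which meets each of its rays exactly once. Since $C_0$ is empty,
$C^+_{m,S}$ is homeomorphic to $\Omega_P$. Thus b) follows from Theorem \ref{A}.
The theorem is proved.

\section{Relations in the cluster modular groupoid}\label{rel}

Embed the exchange graph $E$ into $C$ by joining the barycenters of adjacent maximal
simplices through their common facet. For a cluster variable $x$, let $E_x\subset E$ be
the subgraph of the clusters containing $x$.

\begin{lemma}\label{pi}
For $n\ge2$ this embedding induces an isomorphism $\pi_1(E)/N\cong\pi_1(C)$.
\end{lemma}

{\bf Proof}. Attach to $E$ a cone over each $E_x$, and denote the resulting complex by
$Y$. The graphs $E_x$ are connected by (F2), so $\pi_1(Y)=\pi_1(E)/N$. Extend the
embedding to a map $Y\to C$ by sending the cone over $E_x$ into the star of $x$.

The cones are contractible, and they cover $Y$ because $n\ge2$. Two or more of them
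intersect in the graph of the clusters containing the corresponding variables. This graph
is non-empty exactly when the variables span a simplex of $C$, and then it is connected
by (F2). So $C$ is the nerve of the covering, and $Y\to C$ is a nerve map. By the nerve
theorem for fundamental groups \cite{Bj}, it induces an isomorphism on $\pi_1$.
The lemma is proved.

\paragraph{Proof of Theorem \ref{D}.}
a) By Lemma \ref{pi}, every loop in $C$ is homotopic to one passing only through the
interiors of maximal simplices and of their facets. In the cone over a maximal simplex,
the points of weight zero lie in a linear subspace of codimension $f\ge3$. So the loop can
be moved off $C_0$. By Theorem \ref{A}, the space $C-C_0$ is homotopy equivalent to
$S^{f-1}$, which is simply connected. Hence $\pi_1(C)=1$, and $N=\pi_1(E)$.

b) By Theorem \ref{B} and Lemma \ref{pi}, the winding number of the weight around the
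origin of the plane $V$ is an isomorphism $\pi_1(E)/N\to\Z$. By (F3) we have
$\wt\circ\sigma=-\wt$. A presentation of $\sigma$ by mutations is a path $\gamma$ in $E$
from a cluster to its image under $\sigma$. Along $\gamma$ the weight turns through an odd
multiple of $\pi$, and along $\sigma\gamma$ it turns through the same angle. The relation
$\sigma^2=1$ is the concatenation of these two paths, so its winding number is odd.
The theorem is proved.

\paragraph{Proof of Corollary \ref{E}.}
Here $f=2$, $\sigma^2=1$ and $n=8(2g-1)\ge3$. The kernel of $\widehat\Gamma\to\Gamma$ is
the quotient of $\pi_1(E)$ by the normal subgroup generated by the squares and the
pentagons \cite[Section 2.6]{FG}. These relations are local, so the kernel surjects onto
$\pi_1(E)/N\cong\Z$. The square of any lift of $\sigma$ lies in the kernel and is mapped to
an odd integer. So it has infinite order. The corollary is proved.

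\end{document}
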